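\documentclass{amsart}
\usepackage{amssymb,amsmath}

\renewcommand{\subsection}{%
  \removelastskip\vskip.5\baselineskip\refstepcounter{subsection}%
  \noindent{\bf (\thesubsection)} }

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\bP{\mathbb{P}}
\def\hp{\mathfrak{h}}
\let\mf\mathfrak
\let\mc\mathcal
\let\wt\widetilde
\let\ol\overline
\let\bs\backslash
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\bN}{\mathbf{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}

\title[On mod $p$ representations without geometric lifts]
{On two dimensional mod $p$ representations\\without geometric lifts}
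\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Snowden proved that, for $p \ne 2,5$, every odd irreducible two dimensional
mod $p$ representation of a totally real field is the $\mf{p}$-torsion of a
$\GL_2$-type abelian variety.  We show that the analogous statement is false
over the function field of every complex curve.  There are two main results.
(1) For all but finitely many $q$, a generic $\SL_2(\F_q)$-representation with
many branch points has no lift of geometric origin, whatever coefficient field
and whatever extra ramification one allows.  (2) In every Hilbert modular
variety, every subvariety of dimension at least seven is of general type; the
same holds in every irreducible quotient of a polydisc, with seven replaced by
an absolute constant.  As an application, a $\GL_2$-type abelian variety over
$\Q(t_1,\ldots,t_n)$ has at most six moduli.
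\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection
Let $F$ be a field with absolute Galois group $G_F$ and let
$\ol{\rho}:G_F \to \GL_2(\ol{\F}_p)$ be irreducible.  The weakest form of
Serre's conjecture for $F$ asks whether $\ol{\rho}$ is the reduction of a two
dimensional representation coming from geometry, with no restriction on level
or coefficients.  For $F$ totally real, $p \ne 2,5$ and $\ol{\rho}$ odd,
Snowden \cite[Theorem~1.1.3]{Sn} showed that it is:  $\ol{\rho}$ is the
$\mf{p}$-torsion of a $\GL_2$-type abelian variety.  For global function fields
of characteristic different from $p$ there is a positive answer by de~Jong
\cite{dJ} and Drinfeld, when $p$ is odd and $\ol{\rho}$ is geometrically
irreducible.  We answer the question for function fields of complex curves.

\begin{theorem}
\label{mainthm}
There are absolute constants $q_0$ and $m_0$ with the following property.  Let
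$q \ge q_0$ be a prime power, let $C$ be a smooth projective complex curve of
genus $g$, and let $x_1,\ldots,x_n$ be generic points of $C$, where
$n>(2g+m_0)(q+1)$.  Let
\[
\ol{\rho}:\pi_1(C \setminus \{x_1,\ldots,x_n\}) \to \SL_2(\F_q)
\]
be a surjection with non-scalar monodromy at each $x_i$.  Then $\ol{\rho}$ has
no arithmetic lift on any non-empty Zariski open subset of $C$.  In particular,
it has no lift of geometric origin.
\end{theorem}

The terms are defined in \S\ref{ss:defs}, and a sharper statement is
Theorem~\ref{thm:trdeg}.  Some $q$ must be excluded:  twists of $X(5)$ have
genus zero, so every representation of $G_{\C(C)}$ in $\SL_2(\F_5)$ comes from
an elliptic curve.

\begin{corollary}
\label{maincor}
Let $\ol{\rho}$ be as in the theorem.
\begin{enumerate}
\item It is not the $\mf{p}$-torsion of a $\GL_2$-type abelian variety over
$\C(C)$, of any dimension.
\item Let $k \subset \C$ be a finitely generated field such that $C$ and
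$\ol{\rho}$ descend to $k$.  Then the resulting representation of $G_{k(C)}$
has no lift to $\GL_2(\ol{\Z}_p)$ ramified at only finitely many closed points
of $C$.
\end{enumerate}
\end{corollary}

Thus the analogues of both parts of Snowden's theorem fail.  The difficulty in
proving this is that a lift may have an arbitrarily large coefficient field.
One must treat all Hilbert modular varieties, and all their quaternionic
relatives, at once, and a level structure at one fixed prime has little effect
on their geometry when the dimension is large.  The estimate which overcomes
this also gives our second main result.  Write $\hp$ for the upper half plane.

\begin{theorem}
\label{mainthm2}
Let $\Lambda \subset \PSL_2(\R)^r$ be an irreducible lattice, possibly with
torsion, and let $Z$ be an irreducible subvariety of $\Lambda \bs \hp^r$.  If
$\dim Z \ge m_0$ then $Z$ is of general type.  If $\Lambda$ comes from a totally
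indefinite quaternion algebra, for instance if it is a Hilbert modular group,
then $\dim Z \ge 7$ suffices.
\end{theorem}

Here ``general type'' refers to a smooth projective model; it is not meant in
the logarithmic or orbifold sense.

\begin{corollary}
\label{maincor2}
Let $A$ be an abelian variety over $\Q(t_1,\ldots,t_n)$ on which an order in a
number field of degree $\dim A$ acts.  Then the image of the associated map to
the moduli space of polarized abelian varieties has dimension at most six.
\end{corollary}

\subsection\label{ss:defs}
Fix a countable algebraically closed subfield $k_0 \subset \C$ and a model of
$C$ over it.  The points $x_1,\ldots,x_n$ are \emph{generic} if they generate a
field of transcendence degree $n$ over $k_0$.  Let $p$ be the characteristic of
$\F_q$ and let $S$ be a finite subset of $C$ containing the $x_i$.  A
\emph{lift} of $\ol{\rho}$ on $C \setminus S$ is a continuous representation
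$\rho$ of the \'etale fundamental group of $C \setminus S$ in
$\GL_2(\ol{\Z}_p)$ which reduces to $\ol{\rho}$.  It is \emph{arithmetic} if its
isomorphism class has finite orbit under $G_k$, for some finitely generated
field $k$ over which $(C,S)$ is defined.  It is \emph{of geometric origin} if,
on an open subset, it is a summand of $R^if_*\ol{\Q}_p$ for a smooth projective
$f$.  Such a lift is arithmetic, because $f$ descends to some $k$ and $G_k$
permutes the constituents of $R^if_*\ol{\Q}_p$.

\subsection
The closest predecessor of Theorem~\ref{mainthm} is due to Landesman and Litt
\cite{LL}.  They prove that on a generic pointed curve of genus $g$ every
arithmetic local system of rank less than $\sqrt{g+1}$ has finite image, and
they deduce examples of residual representations with no arithmetic lift
\emph{unramified outside the marked points}.  Their method needs the punctures
to be generic, so it does not allow the auxiliary ramification on which lifting
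theorems such as \cite{Ra} depend.

For $Z$ a whole Hilbert modular variety, Theorem~\ref{mainthm2} is due to
Tsuyumine \cite{Ts}.  Results on subvarieties are proved in \cite{BT},
\cite{Br} and \cite{Ca}, but their hypotheses on the level or on $\dim Z$
depend on the ambient dimension.  As far as we know, the uniform statement is
new.

We should say what is not proved.  We do not settle the case left open in
\cite[Corollary~1.1.2]{Sn}, the construction of an abelian variety for every
weight two representation of a totally real field of even degree.  Also, our
counterexamples need transcendental branch points.  The question remains open
here for $\ol{\Q}(t)$ and for totally imaginary number fields.

\subsection
The argument is arranged as follows.
\begin{itemize}
\item In \S\ref{s:period} we recall the period map of a rank two local system.
Using the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite{MPT}, we show
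that if it has rank $m$ then \emph{any} $m$ of its coordinates are independent.
\item In \S\ref{s:potential} we construct a function on $\hp^r$ which measures
the depth of cusps and elliptic points uniformly in the lattice.  At the cusps
this is the idea of Bakker and Tsimerman \cite{BT}, and the method of gluing
potentials goes back to Hwang and To \cite{HT}.  Elliptic points of large order
need a further argument.
\item In \S\ref{s:large} we average over all choices of $m$ coordinates.  This
proves Theorem~\ref{mainthm2} and rules out lifts whose period map has large
rank.
\item In \S\ref{s:small} we study maps from a family of Galois covers to a
variety of small dimension.  The use of the rationally connected fibration is
modeled on \cite{GHMS}.
\item In \S\ref{s:proof} we prove Theorem~\ref{mainthm}, using the
classification of rank two local systems \cite{CS}, \cite{LPT} and the Jordan
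property \cite{PS}, \cite{Bi}.
\end{itemize}

\subsection
The following conventions are in force.
\begin{itemize}
\item Varieties are complex, irreducible and quasi-projective, and $\pi_1$ is
the topological fundamental group.  We fix an isomorphism
$\ol{\Q}_p \cong \C$.
\item $E$ is a totally real field of degree $d$, with norm $\bN$, and $D$ is a
quaternion algebra over $E$.  The set of real places where $D$ splits is
$\Sigma$, and $r=\#\Sigma$.
\item The coordinates on $\hp^{\Sigma}$ are $z_\tau$, with imaginary parts
$y_\tau$.  We put $\phi=-\frac{1}{r}\sum_{\tau\in\Sigma}\log y_\tau$.  For
$I \subset \Sigma$ we put $dz_I=\bigwedge_{\tau \in I}dz_\tau$.
\item ``Psh'' stands for plurisubharmonic.
\end{itemize}

\section{Period maps}
\label{s:period}

\subsection
Let $U$ be a smooth variety with universal cover $\wt{U}$.  We say that
$\varrho:\pi_1(U) \to \PGL_2(\C)$ is \emph{of Hodge type} if its image $\Gamma$
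is Zariski dense, the traces of $\Ad\varrho$ are algebraic integers, and every
Galois conjugate of $\Ad\varrho$ underlies a polarizable complex variation of
Hodge structure.  The next lemma is well known; see \cite{CS}.

\begin{lemma}
\label{lem:period}
Let $\varrho$ be of Hodge type.  There are $E$ and $D$, with
$\Sigma \ne \emptyset$, and a congruence group
$\Lambda \subset D^\times/E^\times$ acting on $\hp^\Sigma$, such that:
\begin{enumerate}
\item $\Gamma$ lies in $\Lambda$ and is Zariski dense in
$\mathbf{G}=\Res_{E/\Q}\PGL_1(D)$;
\item $\tr\Ad\gamma$ is an algebraic integer for every $\gamma \in \Lambda$;
\item there is a $\varrho$-equivariant holomorphic map
$z:\wt{U} \to \hp^\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be the number field generated by the traces of $\Ad\varrho$.  Each
conjugate of $\Ad\varrho$ is self-dual and preserves a hermitian form, so $E$ is
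totally real.  By \cite{Vi}, $\Gamma$ preserves an $E$-form of $\mf{sl}_2$,
which consists of the trace zero elements of some $D$.  Since the traces are
integral, it preserves a lattice in this form.  Distinct embeddings of $E$ give
different characters of $\Gamma$, so Goursat's lemma gives density in
$\mathbf{G}$.  As $\Gamma$ is infinite, $\Sigma$ is non-empty.

The Hodge decomposition on an irreducible local system is unique up to a shift
\cite{De2}, so it can be normalized to be a Lie algebra grading.  For
$\tau \in \Sigma$ the polarization is indefinite, and this grading is
non-trivial.  Its top piece is a holomorphically varying nilpotent line which is
not isotropic for the polarization.  Such a line is a non-real point of
$\bP^1(\C)$.  By connectedness these points lie in one half plane, which
$\Gamma$ preserves and which we identify with $\hp$.  This defines $z_\tau$.
Take $\Lambda$ to be the stabilizer of the lattice and of these half planes.
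\end{proof}

We call $z$ the \emph{period map}, and the generic rank $m$ of its differential
the \emph{period rank} of $\varrho$.  By the theorems of Baily--Borel and Borel,
the induced map $U \to \Lambda \bs \hp^\Sigma$ is a morphism of varieties.  An
element $\gamma \ne 1$ of $\Lambda$ is non-trivial in every factor, and so has
at most one fixed point in $\hp^\Sigma$.

\subsection\label{ss:local}
Consider a smooth point of a boundary divisor in a smooth partial
compactification of $U$.  Let $t$ be a local equation for the divisor and let
$\gamma \in \Lambda$ be the local monodromy.  By the monodromy theorem $\gamma$
is unipotent or of finite order.  If $\gamma=1$ then $z$ extends across $t=0$.
Otherwise we define numbers $\alpha_\tau$, for $\tau \in \Sigma$, as follows.
\begin{itemize}
\item Suppose $\gamma$ has finite order.  Let $w_\tau$ be the coordinate on the
unit disc centered at its fixed point.  Then $\gamma$ multiplies $w_\tau$ by
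$e^{2\pi i\alpha_\tau}$, with $0<\alpha_\tau<1$.  The function
$t^{-\alpha_\tau}w_\tau$ is single valued and $o(1/|t|)$, hence holomorphic.
\item Suppose $\gamma$ is unipotent, and choose coordinates in which it is
$z_\tau \mapsto z_\tau+\lambda_\tau$.  Applying the removable singularity
theorem to $e^{2\pi iz_\tau/|\lambda_\tau|}$ shows that $\lambda_\tau>0$ and that
$z_\tau-\frac{\lambda_\tau}{2\pi i}\log t$ is holomorphic.  We put
$\alpha_\tau=0$.
\end{itemize}
In both cases a holomorphic vector field $v$ tangent to $t=0$ satisfies
\begin{equation}
\label{eq:local}
|dz_\tau(v)|/y_\tau=O(|t|^{\alpha_\tau}).
\end{equation}
We write $\alpha=\frac{1}{r}\sum_{\tau \in \Sigma}\alpha_\tau$.

\subsection
The following proposition is what allows us to average over the coordinates.

\begin{proposition}
\label{prop:indep}
Let $\varrho$ be of Hodge type with period rank $m$.  For every
$I \subset \Sigma$ with $\#I=m$, the form $dz_I$ on $\wt{U}$ is not identically
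zero.
\end{proposition}

\begin{proof}
After passing to a finite cover of $U$ we may assume $\Lambda$ is torsion-free.
Let $Y=\Lambda \bs \hp^\Sigma$, and let $Z \subset Y$ be the closure of the
image of $U$.  We use \cite[Theorem~1.1]{MPT}:  if
$W \subset \hp^\Sigma \times Y$ is algebraic, then any component of its
intersection with the graph of $\hp^\Sigma \to Y$ of dimension greater than
$\dim W-r$ projects into a proper weakly special subvariety of $Y$.

Suppose $dz_I=0$.  Then the fibers of $(z_\tau)_{\tau \in I}$ on a local branch
of the inverse image of $Z$ have positive dimension.  The varieties
$W=(\{\mathrm{point}\} \times \hp^{\Sigma \setminus I}) \times Z$ have dimension
$r$.  Hence an open subset of $Z$ is covered by proper weakly special
subvarieties of positive dimension.

Such a subvariety is the image of an orbit $\mathbf{H}(\R)^+P$.  Here
$\mathbf{H} \ne 1,\mathbf{G}$ is a connected semi-simple $\Q$-subgroup of
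$\mathbf{G}$, normalized by the Hodge circle at $P$.  Since it is defined over
$\Q$, the group $\mathbf{H}$ surjects onto each factor of $\mathbf{G}_\C$.  It is
therefore a product of twisted diagonals, each involving at least two factors,
and it is its own normalizer.  So it contains the Hodge circle, and the orbit
satisfies an equation $z_{\tau'}=\mu(z_\tau)$, with $\tau \ne \tau'$ and $\mu$ a
M\"obius transformation determined by $\mathbf{H}$.

There are countably many such equations, so one of them holds on all of
$\wt{U}$.  But the Zariski closure of $z(\wt{U})$ in $(\bP^1)^\Sigma$ is stable
under $\Gamma$, hence under $\mathbf{G}(\C)$, and so is the whole space.  This is
a contradiction.
\end{proof}

\section{A potential function}
\label{s:potential}

\subsection
Keep the notation of Lemma~\ref{lem:period}.  In this section we prove:

\begin{proposition}
\label{prop:eta}
There is an absolute constant $c>0$ such that, for every $\Lambda$, there is a
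$\Lambda$-invariant function $\eta:\hp^\Sigma \to [-\infty,0]$, finite outside a
discrete set, with the following properties.
\begin{enumerate}
\item The function $\eta+\phi$ is psh.
\item In the setting of \S\ref{ss:local}, if $\gamma \ne 1$ then
\[
\alpha\log|t|+\eta(z) \le c\log|t|+O(1).
\]
\end{enumerate}
When $r=d$ one can take $c=2/13$.
\end{proposition}

Since $\eta \le 0$, condition (2) is automatic when $\alpha \ge c$.  A change of
coordinates on $\hp$ alters $\phi$ by a pluriharmonic function, so (1) can be
checked in any coordinates.

For $\gamma$ of finite order $N>1$, put $\delta(\gamma)=3-\tr\Ad\gamma$.  This is
a non-zero integer of $E$.  Its conjugates are the numbers $|1-\zeta|^2$, with
$\zeta$ equally distributed over the primitive $N$th roots of unity.  At
$\tau \in \Sigma$ we have
\begin{equation}
\label{eq:angle}
\tau(\delta(\gamma))^{1/2}=2\sin(\pi\alpha_\tau) \le 2\pi\alpha_\tau.
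\end{equation}

\subsection
First suppose $r=d$.  If $\gamma \ne 1$ has finite order then
$\bN\delta(\gamma) \ge 1$.  So \eqref{eq:angle} and the inequality of arithmetic
and geometric means give $\alpha \ge 1/2\pi>2/13$.  Only unipotent elements need
attention.

Write a non-trivial unipotent element of $\Lambda$ as $1+\nu$, with $\nu \in D$
nilpotent.  Let $\|\nu\|_{z_\tau}$ be the Hilbert--Schmidt norm of
$a^{-1}\tau(\nu)a$, where $a \in \SL_2(\R)$ takes $i$ to $z_\tau$.  Put
$u_\nu(z)=\prod_\tau\|\nu\|_{z_\tau}^{-1/d}$.  In coordinates where $1+\nu$ is
translation by $(\lambda_\tau)$,
\[
u_\nu=\prod_\tau\big(y_\tau/|\lambda_\tau|\big)^{1/d}.
\]
This is concave in $(y_\tau)$, so $-u_\nu$ is psh.

If $E\nu \ne E\nu'$ then $\tr(\nu\nu')$ is non-zero.  It is an algebraic integer,
because $(2+\tr(\nu\nu'))^2-1$ is the adjoint trace of $(1+\nu)(1+\nu')$.  By
Cauchy--Schwarz,
\[
1 \le |\bN\tr(\nu\nu')| \le (u_\nu u_{\nu'})^{-1}.
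\]
For each line $\xi=E\nu$, let $u_\xi$ be the supremum of the $u_\nu$ with
$\nu \in \xi$ and $1+\nu \in \Lambda$.  These functions are proportional to one
another.  The last inequality shows that $u_\xi$ is finite and that
$u_\xi u_{\xi'} \le 1$ for $\xi \ne \xi'$.

Put $\theta=1.01$.  The functions $\log u_\xi$ have a common Lipschitz constant,
so the closed sets $\{u_\xi \ge \theta\}$ are uniformly separated.  Let
$h(u)=\log u-u+1$ for $u \ge 1$ and $h(u)=0$ for $u \le 1$, and define
\[
\eta=\sum_\xi h(u_\xi/\theta).
\]
Near any point at most one term is non-zero.  In coordinates adapted to $\xi$
we have $\phi=-\log u_\xi+\mathrm{const}$.  The function $h(u)-\log u$ is convex
and decreasing, and (1) follows.  If the local monodromy is $1+\nu$, then
$u_\xi \ge u_\nu=\frac{1}{2\pi}\log(1/|t|)+O(1)$.  As $1/(2\pi\theta)>2/13$, we
obtain (2).

\subsection
Now suppose $r<d$.  Then $\Lambda$ has no non-trivial unipotent elements, but
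$\alpha$ can be very small.  We show that in that case the elliptic points are
far apart.

Since $\int_0^1\log(2\sin\pi x)\,dx=0$, we can fix $0<\epsilon<1$ with
\[
\int_0^1\log\max(2\sin\pi x,\epsilon)\,dx<1/6.
\]
Primitive roots of unity equidistribute.  So we can fix $N_0 \ge 2$ such that,
for $N>N_0$, the average of $\log\max(|1-\zeta|,\epsilon)$ over the primitive
$N$th roots is at most $1/6$, and also $N^{2/\varphi(N)} \le \sqrt{2}$.  Call an
element of $\Lambda$ \emph{large} if its order is finite and exceeds $N_0$.  The
product of the numbers $1-\zeta$ is at most $N$, so a large element satisfies
\begin{equation}
\label{eq:norm}
1 \le \bN\delta(\gamma) \le 2^{d/2}.
\end{equation}
Put $R=d/6-2r$ and $c_1=\epsilon/(2\pi e^2)$.

\begin{lemma}
\label{lem:angles}
If $\gamma$ is large then
$e^{R/r}\prod_{\tau \in \Sigma}\alpha_\tau^{1/r} \ge c_1$.
\end{lemma}

\begin{proof}
Put $s_\tau=\tau(\delta(\gamma))^{1/2}$ for every real place $\tau$.  Then
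\[
\sum_{\tau \in \Sigma}\log(\epsilon/s_\tau) \le
\sum_{\text{all }\tau}\big(\log\max(s_\tau,\epsilon)-\log s_\tau\big) \le d/6,
\]
by the choice of $N_0$ and \eqref{eq:norm}.  Now use \eqref{eq:angle}.
\end{proof}

For $P \in \hp^\Sigma$, let $(w_\tau)$ be disc coordinates centered at $P$ and put
$\phi_P=-\sum_\tau\log(1-|w_\tau|^2)$.  This differs from $r\phi$ by a
pluriharmonic function.

\begin{lemma}
\label{lem:sep}
Let $P \ne P'$ be the fixed points of large elements $\gamma$ and $\gamma'$.
Then the sets $\{\phi_P \le R\}$ and $\{\phi_{P'} \le R\}$ are disjoint.
\end{lemma}

\begin{proof}
The commutator of lifts of $\gamma$ and $\gamma'$ is a well-defined element of
$D$ of reduced norm one.  Let $\kappa$ be its reduced trace minus two.  This is
an algebraic integer by Lemma~\ref{lem:period}(2).  The classical formula for
the commutator of two rotations is
\[
|\tau(\kappa)|=\tfrac14\,\tau(\delta(\gamma))\,\tau(\delta(\gamma'))\,b_\tau^2.
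\]
For $\tau \in \Sigma$, the number $b_\tau$ is the hyperbolic sine of the distance
from $P_\tau$ to $P'_\tau$.  For $\tau \notin \Sigma$ it is the sine of the angle
between the two axes.  Thus $\kappa \ne 0$, and \eqref{eq:norm} gives
$\prod_{\tau \in \Sigma}b_\tau^2 \ge 2^d$.

The exponential of the distance from $0$ to $w$ is at most $4/(1-|w|^2)$.  A
common point of the two sets would therefore give
\[
\prod_{\tau \in \Sigma}b_\tau^2 \le 64^re^{4R}<e^{2d/3}<2^d. \qedhere
\]
\end{proof}

\subsection
We finish the proof of Proposition~\ref{prop:eta}, with
$c=\min(c_1,1/N_0,2/13)$.  If $\gamma \ne 1$ is not large then
$\alpha \ge 1/N_0$.  If $R \le 0$ then Lemma~\ref{lem:angles} gives
$\alpha \ge c_1$ for large $\gamma$, and we take $\eta=0$.  So assume $R>0$.

The function $f(x)=-\log(1-e^{2x})$ on $(-\infty,0)$ is convex and increasing,
and $f'=2(e^f-1)$.  Put $\Phi(x)=\sum_\tau f(x_\tau)$ on $(-\infty,0)^\Sigma$.
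Let $\Psi$ be the supremum of the affine functions tangent to $\Phi$ at points
where $\Phi \ge R$.  Then $\Psi$ is convex and non-decreasing in each variable.
We have $\Psi \le \Phi$, with equality where $\Phi \ge R$.

It follows that $\psi_P=\Psi((\log|w_\tau|)_\tau)$, extended by limits to the
coordinate hyperplanes, is psh.  It is finite away from $P$, is at most
$\phi_P$, and equals $\phi_P$ where $\phi_P \ge R$.  Define
\[
\eta=\frac{1}{r}\sum_P(\psi_P-\phi_P),
\]
where $P$ runs over the discrete set of fixed points of large elements.  By
Lemma~\ref{lem:sep}, near any point at most one term is non-zero.  This gives
(1).

For (2), let $\gamma$ be large, with fixed point $P$ and with $\alpha<c$.
Consider the tangent to $\Phi$ at a point $x$ with $\Phi(x) \ge R$.  Its
derivative in the direction $(\alpha_\tau)$ is
\[
2\sum_\tau\alpha_\tau(e^{f(x_\tau)}-1)
\ge 2r\Big(e^{R/r}\prod_\tau\alpha_\tau^{1/r}-\alpha\Big)
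\ge 2r(c_1-\alpha),
\]
by the inequality of the means and Lemma~\ref{lem:angles}.  All these tangents
are at most $rf(-1)$ at the point $(-1,\ldots,-1)$.  Since
$\log|w_\tau| \le \alpha_\tau\log|t|+O(1)$, we get
$\psi_P \le 2r(c_1-\alpha)\log|t|+O(1)$.  As $\phi_P \ge 0$,
\[
\eta(z) \le 2(c_1-\alpha)\log|t|+O(1) \le (c-\alpha)\log|t|+O(1).
\]
This proves the proposition.  From now on $m_0=\lceil 2/c \rceil$.

\section{Period maps of large rank}
\label{s:large}

\subsection
Let $\varrho$ be of Hodge type with period rank $m$.  For local holomorphic
vector fields $v=(v_1,\ldots,v_m)$ on $U$ and $0 \le \beta \le m$, put
\[
\omega_\beta(v)=\binom{r}{m}^{-1}\sum_{\#I=m}
\log\frac{|dz_I(v)|}{\prod_{\tau \in I}y_\tau}+\beta\eta(z).
\]
This does not depend on the branch of $z$.  Each $\tau$ belongs to a proportion
$m/r$ of the sets $I$, so
\begin{equation}
\label{eq:psh}
\omega_\beta(v)=\binom{r}{m}^{-1}\sum_{\#I=m}\log|dz_I(v)|
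+\beta(\eta+\phi)(z)+(m-\beta)\phi(z).
\end{equation}
Thus $\omega_\beta(v)$ is psh.  By Proposition~\ref{prop:indep} it is not
identically $-\infty$, provided the $v_i$ are generically independent modulo the
kernel of $dz$.  Suppose the $v_i$ are tangent to a boundary divisor $t=0$ with
non-trivial monodromy.  Then \eqref{eq:local} and Proposition~\ref{prop:eta}
give
\begin{equation}
\label{eq:pole}
\omega_\beta(v) \le m\alpha\log|t|+\beta\eta(z)+O(1) \le \beta c\log|t|+O(1).
\end{equation}

\begin{proposition}
\label{prop:gt}
Suppose $m=\dim U$ and $m>1/c$.  Then a smooth compactification $X$ of $U$ is of
general type.  If $r=d$ then $m \ge 7$ suffices.
\end{proposition}

\begin{proof}
Take $\beta=1/c$, with $c=2/13$ if $r=d$.  As $v$ runs over local frames of
$T_X$, the functions $\omega_\beta(v)$ are the weights of a singular metric on
$K_X|_U$.

We claim they are bounded above near a general point of each boundary divisor.
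If the monodromy is trivial then $z$ extends and this is clear.  Otherwise apply
\eqref{eq:pole} to $(t\partial_t,\partial_2,\ldots,\partial_m)$.  Replacing
$t\partial_t$ by $\partial_t$ subtracts $\log|t|$, and $\beta c=1$.  This proves
the claim.

The weights therefore extend as psh functions outside codimension two, and so to
all of $X$.  By the last term of \eqref{eq:psh}, the curvature current dominates
a K\"ahler form on the open set where $z$ is an immersion.  A line bundle with a
positive curvature current whose absolutely continuous part has positive volume
is big \cite[Theorem~1.2]{Bo}.  So $K_X$ is big.
\end{proof}

\subsection
We deduce Theorem~\ref{mainthm2} and its corollary.

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
Since $r>1$, Margulis' theorem shows that $\Lambda$ is an arithmetic subgroup of
some $D^\times/E^\times$.  It acts freely outside a discrete set.  So a small
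smooth Zariski open $U \subset Z$ carries a representation
$\varrho:\pi_1(U) \to \Lambda$, and the sum of the conjugates of $\Ad\varrho$ is
a polarizable integral variation of Hodge structure.

The image of $\varrho$ is infinite, because bounded holomorphic functions on a
variety are constant.  The identity component of its Zariski closure is
semi-simple \cite[4.2.9]{De1}.  So $\varrho$ is dense in $\PGL_2$, and is of
Hodge type.  By uniqueness of Hodge decompositions, its period map has the same
coordinates as the given map $\wt{U} \to \hp^r$, up to repetition and M\"obius
transformations.  Its period rank is thus $\dim Z$.  If $D$ is totally
indefinite then no conjugate of $\varrho$ is unitary, so the algebra attached to
$\varrho$ is totally indefinite too.  Now apply Proposition~\ref{prop:gt}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor2}]
Let $K$ be the number field.  The Lie algebra of $A$ has dimension one over the
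field $K(t_1,\ldots,t_n)$.  So $H^1(A)$ is a sum of Galois conjugate rank two
variations, each with Hodge numbers $(1,1)$.  If $A$ is not isotrivial then, as
above, their projective monodromy is of Hodge type with $r=d$.  The number of
moduli of $A$ is the period rank.  The image in $\Lambda \bs \hp^\Sigma$ is
unirational, so by Theorem~\ref{mainthm2} its dimension is at most six.
\end{proof}

\subsection\label{ss:family}
We turn to families of punctured curves.  Let $B$ be a smooth variety and let
$\mc{S} \subset C \times B$ be a union of $s$ disjoint sections.  For $b \in B$,
let $S \subset C$ be the fiber of $\mc{S}$, and let $\mc{T}$ be the restriction of
$T_{C \times B}(-\log\mc{S})$ to $C \times \{b\}$.  There is an exact sequence
\[
0 \to T_C(-S) \to \mc{T} \to T_bB \otimes \mc{O}_C \to 0.
\]
Its boundary map $T_bB \to H^1(C,T_C(-S))$ is the Kodaira--Spencer map.  Let $j$
be the rank of this map.

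\begin{lemma}
\label{lem:degree}
Let $\mc{Q}$ be a locally free quotient of $\mc{T}$, of rank $m$, such that
$T_C(-S) \to \mc{Q}$ is non-zero.  Then
\[
\deg\mc{Q} \ge 2-2g-s+\max(0,j-m+1).
\]
\end{lemma}

\begin{proof}
The sheaf $\mc{N}=\mc{Q}/T_C(-S)$ is globally generated of rank $m-1$.  It
therefore contains $\mc{O}_C^{m-1}$, with a torsion quotient of length
$\deg\mc{N}$.  Hence $\deg\mc{N} \ge 0$ and $h^0(\mc{N}) \le m-1+\deg\mc{N}$.
The Kodaira--Spencer map factors through $H^0(\mc{N})$, so $j \le h^0(\mc{N})$.
\end{proof}

\begin{proposition}
\label{prop:large}
Let $\varrho$ be of Hodge type on $U=(C \times B) \setminus \mc{S}$.  Suppose it
has non-trivial monodromy along each of the $s$ sections and infinite image on
the fibers.  If its period rank $m$ is at least $m_0$ then $s \le 2g-2$.
\end{proposition}

\begin{proof}
Choose $b$ so that none of the forms $dz_I$ with $\#I=m$ vanishes at every point
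of the fiber.  By the local descriptions in \S\ref{ss:local}, the generic kernel
of $dz$ extends to a subbundle of $\mc{T}$.  Let $\mc{Q}$ be the quotient, which
has rank $m$.  The map $z$ is not constant on the fiber, since stabilizers in
$\Lambda$ are finite.  So Lemma~\ref{lem:degree} gives
$\deg\mc{Q} \ge 2-2g-s$.

As $v$ runs over lifts of local frames of $\mc{Q}$, the functions $\omega_m(v)$
on the fiber are the weights of a singular metric on $\det\mc{Q}^\vee$.  They are
subharmonic off $S$ and not identically $-\infty$.  By \eqref{eq:pole} they
extend across each point of $S$, with Lelong number at least $cm$.  Therefore
$-\deg\mc{Q} \ge cms$.  We conclude that $(cm-1)s \le 2g-2$, and $cm \ge 2$.
\end{proof}

\section{Maps to varieties of small dimension}
\label{s:small}

\subsection
Let $G$ be a finite non-abelian simple group whose elements have order at most
$e$.  Let $\mc{S} \subset C \times B$ consist of $n$ disjoint sections, and let
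$a$ be the dimension of the image of the resulting map $B \to C^n$.  Let
$\pi:\mc{X} \to C \times B$ be a normal $G$-cover, branched exactly along
$\mc{S}$, with connected fibers over $B$.  Then $\mc{X}$ is smooth over $B$.

\begin{proposition}
\label{prop:small}
Let $Z$ be a variety of dimension $m$ with a faithful action of $G$, and let
$\mc{X} \dashrightarrow Z$ be a dominant equivariant rational map.  Then at least
one of the following holds:
\begin{enumerate}
\item $G$ acts faithfully and birationally on a rationally connected variety of
dimension at most $m$;
\item $a \le n-n/e+2g+m$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $Z$ is smooth and projective.  Let $Z \dashrightarrow W$ be its
maximal rationally connected fibration.  It is canonical, so we may take $W$
smooth and projective with a compatible action of $G$.  If this action is
trivial then $G$ acts faithfully on a general fiber, and (1) holds.  Otherwise
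$G$, being simple, acts faithfully on $W$.  Put $w=\dim W \le m$.

Let $f:\mc{X} \dashrightarrow W$ be the composite, and let $X$ be the fiber of
$\mc{X}$ over a general $b \in B$.  The indeterminacy locus of $f$ has
codimension at least two, so it misses $X$.  The restriction $f|_X$ is
non-constant, since otherwise a general point of $W$ would be fixed by $G$.  The
curves $f(X)$ sweep out $W$, which is not uniruled \cite{GHS}.  The criterion of
Miyaoka and Mori \cite{MM} therefore gives $\deg f^*T_W|_X \le 0$.

The pullback of $T_{C \times B}(-\log\mc{S})$ is the logarithmic tangent bundle
of $\mc{X}$.  So $df$ induces an equivariant, generically surjective map
$\pi^*\mc{T} \to f^*T_W|_X$.  Its kernel is a $G$-stable subbundle, and hence is
pulled back from a subbundle of $\mc{T}$.  We obtain a locally free quotient
$\mc{Q}$ of $\mc{T}$, of rank $w$, and an equivariant injection
\[
\pi^*\mc{Q} \to f^*T_W|_X.
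\]

Let $x \in X$ be a ramification point and let $\sigma \ne 1$ fix it.  Then
$\sigma$ acts trivially on the fiber of $\pi^*\mc{Q}$ at $x$.  It acts
non-trivially on $T_{f(x)}W$, because it is a non-trivial automorphism of $W$ of
finite order.  So the injection is not an isomorphism at $x$.  There are at
least $n\cdot\#G/e$ ramification points.  It follows that
$\deg\mc{Q} \le -n/e$.

On the other hand, the Kodaira--Spencer map at $b$ has rank at least
$a-h^0(T_C) \ge a-3$.  Lemma~\ref{lem:degree} applies because $f|_X$ is
non-constant, and gives $\deg\mc{Q} \ge a-n-2g-w$.  Comparing the two bounds
proves (2).
\end{proof}

\subsection\label{ss:q0}
We can now fix $q_0$.  By Prokhorov--Shramov \cite[Theorem~1.8]{PS} and Birkar
\cite{Bi}, there is a constant $J$ with the following property:  every finite
group of birational automorphisms of a rationally connected variety of dimension
at most $m_0$ has a normal abelian subgroup of index at most $J$.  Choose
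$q_0 \ge 7$ so that $\#\PSL_2(\F_q)>J$ for all $q \ge q_0$.  For
$G=\PSL_2(\F_q)$ and $m \le m_0$, alternative (1) above is then impossible, and
we may take $e=q+1$.

\section{Non-existence of lifts}
\label{s:proof}

\subsection
The following statement contains Theorem~\ref{mainthm}, which is the case $a=n$.

\begin{theorem}
\label{thm:trdeg}
Let $q \ge q_0$, and let $x_1,\ldots,x_n$ be distinct points of $C$ generating a
field of transcendence degree $a$ over $k_0$.  Let
$\ol{\rho}:\pi_1(C \setminus \{x_i\}) \to \SL_2(\F_q)$ be surjective, with
non-scalar monodromy at each $x_i$.  If $\ol{\rho}$ has an arithmetic lift on
some $C \setminus S$ then
\[
a \le n-\frac{n}{q+1}+2g+m_0.
\]
\end{theorem}

Put $G=\PSL_2(\F_q)$.  We first spread the lift out, by an argument like the one
in \cite{LL}.

\begin{lemma}
\label{lem:spread}
Suppose there is an arithmetic lift.  Then there are a smooth variety $B$, a
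union of disjoint sections $\mc{S} \subset C \times B$ with complement $U$, and a
representation $\varrho:\pi_1(U) \to \PGL_2(\ol{\Z}_p)$, such that:
\begin{enumerate}
\item $\varrho$ lifts to $\SL_2(\ol{\Q}_p)$;
\item its reduction has image $G$, both on $U$ and on each fiber;
\item the reduction is ramified along exactly $n$ of the sections, and these
define a map $B \to C^n$ whose image has dimension $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Spread out the points of $S$ over a smooth $k_0$-variety, and let $B$ be its
base change to $\C$.  The outer Galois action on the \'etale fundamental group
of $C \setminus S$ factors through the \'etale fundamental group of $B$.  So the
class of the lift $\rho$ has finite orbit under $\pi_1(B)$.

The group $\pi_1(C \setminus S)$ is free or a surface group, so $\det\rho$ has a
square root.  Twisting gives a representation $\rho_1$ in $\SL_2(\ol{\Z}_p)$.  Its
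orbit is finite too, since a projective representation has finitely many lifts
to $\SL_2$.  After replacing $B$ by a finite cover, its class is fixed.

The group $\pi_1(C \setminus S)$ has trivial center, so
\[
1 \to \pi_1(C \setminus S) \to \pi_1(U) \to \pi_1(B) \to 1
\]
is exact.  By Schur's lemma the projectivization of $\rho_1$ extends to a
representation $\varrho$ of $\pi_1(U)$.  The obstruction to extending $\rho_1$
itself lies in $H^2(\pi_1(B),\{\pm1\}) \subset H^2(B,\{\pm1\})$.  It vanishes
after replacing $B$ by a suitable variety \'etale over it.

The image of $\rho_1$ spans $M_2(\ol{\Z}_p)$ and is normalized by the image of
$\varrho$.  So $\varrho$ takes values in $\PGL_2(\ol{\Z}_p)$.  Its reduction has
finite image, containing $G$ as a normal subgroup, and the quotient by $G$ is a
quotient of $\pi_1(B)$.  One more finite cover of $B$ makes this quotient
trivial.  None of these base changes affects (3).
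\end{proof}

\subsection
We now prove Theorem~\ref{thm:trdeg}.  Take $U$ and $\varrho$ as in the lemma,
and let $U_G \to U$ be the $G$-cover given by the reduction.  A proper algebraic
subgroup of $\PGL_2(\C)$ is solvable or isomorphic to $A_5$.  Since $q \ge 7$,
the restriction of $\varrho$ to a fiber is Zariski dense.

We use the theorem of Corlette and Simpson \cite{CS}, from which the hypothesis
of quasi-unipotence at infinity was removed by Loray, Pereira and Touzet
\cite{LPT}.  It says that, for a Zariski dense representation
$\pi_1(U) \to \SL_2(\C)$, the projectivization either factors through a map from
$U$ to an orbifold curve, or is pulled back from a polydisc Shimura stack.  In
the second case it is of Hodge type.  So there are three cases.

{\it Case 1:  $\varrho$ factors through an orbifold curve $Y$.}  Replacing $Y$
by a finite cover, we may assume $\pi_1(U)$ surjects onto its orbifold
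fundamental group.  The reduction of $\varrho$ then defines a connected $G$-cover
of $Y$.  Its coarse space $Z$ is a curve with a faithful action of $G$, and $U_G$
dominates it equivariantly.

{\it Case 2:  $\varrho$ is of Hodge type, with period rank $m<m_0$.}  Regard the
group $\Lambda$ of Lemma~\ref{lem:period} as a subgroup of $\PGL_2(\ol{\Q}_p)$.
It lies in a compact subgroup of $\PGL_2(L)$, for a finite extension $L/\Q_p$.
Let $\Lambda_0$ consist of its elements which lie in $\PGL_2(\ol{\Z}_p)$ and
reduce into $G$.  This subgroup has finite index and contains the image of
$\varrho$.  Let $\Lambda_1$ be the kernel of $\Lambda_0 \to G$.

The period map induces a $G$-equivariant morphism
$U_G \to \Lambda_1 \bs \hp^\Sigma$.  Let $Z$ be the closure of its image.  It has
dimension $m \ge 1$.  Each non-trivial element of $G$ has at most countably many
fixed points in $\Lambda_1 \bs \hp^\Sigma$, so $G$ acts faithfully on $Z$.

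In Cases 1 and 2, let $\mc{X}$ be the normalization of $C \times B$ in $U_G$.  It
is branched along exactly $n$ sections.  Proposition~\ref{prop:small} and
\S\ref{ss:q0} give the required inequality.

{\it Case 3:  $\varrho$ is of Hodge type, with period rank $m \ge m_0$.}  Remove
from $\mc{S}$ the sections along which $\varrho$ has trivial monodromy.  At least
$n$ sections remain.  Proposition~\ref{prop:large} gives $n \le 2g-2$.  The
inequality then holds because $a \le n$.  This completes the proof. \qed

\subsection
It remains to prove Corollary~\ref{maincor}.  If $\ol{\rho}$ is the
$\mf{p}$-torsion of a $\GL_2$-type abelian variety $A$, then $T_{\mf{p}}A$ is a
lift of geometric origin on the locus of good reduction.  If $\rho$ is a lift as
in (2), then its restriction to the geometric fundamental group of the locus
where it is unramified has $G_k$-invariant isomorphism class.  In both cases we
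have an arithmetic lift, contrary to Theorem~\ref{mainthm}. \qed

\end{document}
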